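\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Conformal Invariance of Critical Planar Ising Models\\
with Large Quasi-Periodic Modulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising model on a doubly periodic planar graph whose couplings are positive real-analytic functions of a phase $\theta+z\cdot\alpha$, $z\in\Z^2$. For an explicit set of frequencies $\alpha$ of full measure, we show that the critical model has a quasi-periodic s-embedding with bounded geometry and bounded origami map. As a consequence, its FK interfaces converge to $\mathrm{SLE}_{16/3}$ after a linear change of coordinates. The modulation may be arbitrarily large, and no symmetry or self-duality is assumed.

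\medskip
\noindent{\it MSC2020:} 82B20, 82B44, 60J67.

\medskip
\noindent{\it Keywords:} Ising Model; Quasi-Periodic Disorder; Conformal Invariance.
\end{abstract}

\section{Introduction}

Let $G\subset\R^2$ be a connected planar graph with straight edges, invariant under $\Z^2$ and with finitely many orbits of edges. We suppose that all degrees are at least three and that each face is bounded by a simple cycle. Our subject is the Ising model on $G$ at inverse temperature $\beta$, with Hamiltonian
\[
-\sum_{e=vw}J_e\,\sigma_v\sigma_w,\qquad \sigma_v=\pm1 .
\]
Let $\{e_i\}$ represent the orbits of edges and let $\T=\R/\Z$. The couplings are subject to three conditions.
\begin{itemize}
\item Quasi-periodicity: for a phase $\theta\in\T$ and a frequency $\alpha\in\R^2$,
\begin{equation}\label{qp}
J_{e_i+z}=J_i(\theta+z\cdot\alpha),\qquad z\in\Z^2;
\end{equation}
\item Positivity and analyticity:
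\begin{equation}\label{an}
\text{each } J_i:\T\to(0,\infty)\text{ is real-analytic};
\end{equation}
\item Diophantine condition: for some $\gamma>0$ and $\tau\in(0,1)$,
\begin{equation}\label{dc}
\|k\alpha\|:=\min_{p\in\Z^2}|k\alpha-p|_\infty\ge\gamma|k|^{-\tau},\qquad k\in\Z\setminus\{0\}.
\end{equation}
\end{itemize}
Almost every $\alpha$ satisfies (\ref{dc}) with any $\tau>1/2$. So does every algebraic $\alpha$ for which $1,\alpha_1,\alpha_2$ are rationally independent \cite{Sch}. Conversely, (\ref{dc}) implies this independence, by Dirichlet's theorem in one variable.

The FK representation gives a set $\omega$ of open edges in a finite graph the weight $2^{k(\omega)}\prod_{e\in\omega}(e^{2\beta J_e}-1)$, where $k(\omega)$ is the number of clusters. We use its standard monotonicity properties freely; see \cite{Gri}. The critical point $\beta_c$ is the infimum of those $\beta$ at which the wired measure on $G$ has an infinite cluster, that is, at which there is spontaneous magnetization.

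For the homogeneous square lattice, critical FK interfaces converge to $\mathrm{SLE}_{16/3}$ \cite{Smi,CDHKS}. The theory was extended to isoradial graphs in \cite{CS}. Chelkak \cite{Che} then treated all doubly periodic models, whose critical point had been found in \cite{Li,CDC}. For aperiodic couplings, the Harris--Luck criterion \cite{Luck} predicts that a modulation with bounded fluctuations does not change the universality class. Gallone and Mastropietro \cite{GM} confirmed this for the energy correlations and the specific heat of quasi-periodic models on $\Z^2$. Their proof is a convergent expansion in the size of the modulation, which therefore has to be small.

We prove universality of the interfaces with no restriction on that size.

\begin{theorem}[Conformal Invariance]\label{main1}
Suppose that (\ref{qp}), (\ref{an}) and (\ref{dc}) hold. Then $\beta_c$ does not depend on $\theta$. There is an invertible real-linear map $\Phi:\R^2\to\C$ such that, for every $\theta$, the critical model drawn on $\Phi(G)$ has the following properties.
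\begin{enumerate}
\item[(i)] Each annulus $\{R<|w-w_0|_\infty<4R\}$ with $R\ge R_0$ contains an open circuit around its hole with probability at least $c>0$, for any boundary condition. The same holds for dual-open circuits. In particular, the magnetization vanishes at $\beta_c$.
\item[(ii)] Let $\Omega$ be a Jordan domain with two marked boundary points. Let $\Omega_\delta$ be Dobrushin domains in $\delta\Phi(G)$ whose wired and free arcs converge uniformly, as $\delta\to0$, to the two arcs of $\partial\Omega$. Then the FK interface converges in law to chordal $\mathrm{SLE}_{16/3}$ in $\Omega$.
\end{enumerate}
\end{theorem}

Let $\Lambda$ be the set of vertices and faces of $G$, the faces being marked periodically by interior points. An s-embedding $\cS:\Lambda\to\C$ draws the quadrilateral around each edge as a tangential quadrilateral whose shape encodes the coupling. It comes with a real function $\cQ$, the origami map. Both are defined in Section 3.

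\begin{theorem}[Quasi-Periodic Embedding]\label{main2}
Suppose that (\ref{qp}), (\ref{an}) and (\ref{dc}) hold. For every $\theta$, the critical model has a proper s-embedding $\cS$ whose edge vectors are real-analytic functions of $\theta+z\cdot\alpha\in\T$. Its edge lengths lie in $[c,C]$, the angles of its quadrilaterals are at least $c$, and
\begin{equation}\label{flat}
|\cS(u)-\Phi(u)|+|\cQ(u)|\le C\qquad\text{for all }u\in\Lambda,
\end{equation}
where $c,C>0$ depend only on $G$, $\{J_i\}$ and $\alpha$.
\end{theorem}

For example, the theorems apply to $J_i=e^{\lambda V_i}$ for any real-analytic $V_i$ and any $\lambda\in\R$. They concern a single phase. The weak modulations of \cite{GM} may depend on two phases, and large modulations of that kind remain open. We also exclude couplings that vanish somewhere, for which a different critical behavior is predicted in layered models \cite{CCL}.

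Some other aperiodic models have been understood by related methods. The results of \cite{Lis,Mah1,Park} start from a given embedding, and \cite{Mah1} raises the problem of finding a suitable embedding from the weights of an infinite graph. Convergence to $\mathrm{SLE}_{16/3}$ is obtained in \cite{Mah2} for near-critical random couplings, and in the preprint \cite{OAI} for weak, symmetric, independent two-valued disorder. To our knowledge, the published results on the model (\ref{qp}) are all perturbative.

Let us outline the proof. The task is to find two bounded solutions of $K\psi=0$, where $K$ is the Kac--Ward operator. We replace $\alpha$ by a rational vector $\alpha_q$ with denominator $q$. The resulting periodic model has two such solutions at its own critical point. We show in Section 4 that their Fourier coefficients satisfy
\begin{equation}\label{key}
|u_k|\le Ce^{-c\,\dist(k-k_0,\,q\Z)}
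\end{equation}
for some $k_0$, uniformly in $q$. This allows us to let $q\to\infty$.

Two estimates lead to (\ref{key}). Let $L(t)$ be the logarithmic determinant per unit volume of $K^*K$ at the complex phase $\theta+it/2\pi$. Because the partition function is a sum of positive terms,
\[
L(t)\le L(0)+Ct^2 .
\]
In Section 2 we deduce that the sequence $u$ has few peaks. This inequality plays the role of vanishing acceleration in Avila's theory \cite{Avi}, and our use of Cramer's rule follows \cite{Jit,BG}.

The second estimate, proved in Section 3, says that $N$ consecutive frequencies carry at most two independent solutions of accuracy $e^{-N^b}$, for some $b<1$. Its proof combines a comparison of the influences of neighboring edges, an idea from \cite{BGK}, with an identity based on Wirtinger's inequality. That identity is a relative of the s-positivity in \cite{Che}.

We write $\ee(t)=e^{2\pi it}$. The constants $c,C>0$ may change from line to line, and they never depend on $q$ or $\theta$.

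\section{Estimates for the operator in Fourier space}

Put $x_e=\tanh(\beta J_e)$, and $x(P)=\prod_{e\in P}x_e$ for a set $P$ of edges. An orientation $h$ of an edge $e$ has an origin $o(h)$, a reversal $\bar h$, and an argument $\arg h\in[0,2\pi)$. Define an antisymmetric matrix on oriented edges by
\begin{equation}\label{defK}
K(h,h')=\sgn(\arg h'-\arg h)\times
\begin{cases}
1&\text{if }o(h')=o(h),\\
-1/x_e&\text{if }h'=\bar h,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The same definition applies to finite graphs in the plane or on a flat torus. For such a graph, with edge set $E$, let $Z=\sum_Px(P)$, where $P$ runs over the subgraphs with even degrees.

\begin{theorem}\label{KW}
For a finite planar graph, $x(E)\Pf K=\pm Z$. For a graph on a flat torus,
\[
x(E)\Pf K=\pm(2Z_0-Z),
\]
where $Z_0$ is the sum over those $P$ that are null-homologous modulo $2$. The signs do not depend on the weights.
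\end{theorem}

\begin{proof}
Let $T(h,h')=x_ee^{iw/2}$ if $h'\ne\bar h$ continues $h$ with turning angle $w\in(-\pi,\pi)$, and $T(h,h')=0$ otherwise. Then
\[
(I-T)(\bar h,h')=i\,x_e\,e^{i(\arg h'-\arg h)/2}K(h,h').
\]
By the Kac--Ward formula, $\det(I-T)$ equals $Z^2$ in the plane \cite{CCK} and $(2Z_0-Z)^2$ on the torus \cite{CDC}.
\end{proof}

Group the oriented edges of $G$ into cells $z\in\Z^2$ according to their origins, with $m$ in each cell. Then $K$ acts on $\psi:\Z^2\to\C^m$ by a finite sum
\[
(K\psi)(z)=\sum_wA_w(\theta+z\cdot\alpha)\,\psi(z+w).
\]
The matrices $A_w$ are analytic on $\T$ and continuous in $(\alpha,\beta)$. On functions of the form $\psi(z)=\ee(\xi\cdot z)\sum_ku_k\ee(k(\theta+z\cdot\alpha))$, with $\xi\in\T^2$, the operator acts through
\begin{equation}\label{dual}
\widehat K(\xi)_{kj}=\sum_w\widehat A_w(k-j)\,\ee\big(w\cdot(\xi+j\alpha)\big),\qquad k,j\in\Z .
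\end{equation}
This is Aubry duality. Shifting both indices by $l$ replaces $\xi$ by $\xi+l\alpha$. For some $\rho_0>0$, the entries of $\widehat K$ and of $B=\widehat K^*\widehat K$ are $O(e^{-\rho_0|k-j|})$, uniformly in $\xi$, in $\alpha$, and in $\beta$ in a compact subset of $(0,\infty)$.

The terms $u_k$ of a sequence may be vectors, or matrices with the Hilbert--Schmidt norm. We call $k$ a \emph{$\rho$-peak} of $u$ if $u_k\ne0$ and $|u_j|\le e^{\rho|j-k|}|u_k|$ for all $j$. The goal of this section is the following.

\begin{theorem}\label{peaks}
Fix $\beta>0$, and fix $\alpha$ satisfying (\ref{dc}). There is $\rho\in(0,\rho_0/2)$ with the following property. For every $\delta>0$ there are a number $N_1$ and a neighborhood of $(\alpha,\beta)$ such that, for all parameters in that neighborhood, a bounded solution of $\widehat K(0)u=0$ has at most $\delta|I|$ $\rho$-peaks in any interval $I$ of length $|I|\ge N_1$.
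\end{theorem}

Note that $\rho$ does not depend on $\delta$. To prove the theorem, for small real $t$ let $K_t$ be the operator with coefficients $A_w(\cdot+it/2\pi)$. Its transform has entries $e^{-t(k-j)}\widehat K_{kj}$. If $M$ is a polynomial in $K_t^*K_t$, then
\[
\cT(M):=\int_\T\tr M(0,0)\,d\theta=\int_{\T^2}\tr\widehat M(\xi)_{00}\,d\xi .
\]
By approximation the same is true for continuous functions of $K_t^*K_t$. Set
\[
L(t)=\inf_{s>0}\cT\big(\log(K_t^*K_t+s)\big).
\]

We use two standard facts. They hold both for squares $Q\subset\Z^2$, with averages over $\theta$, and for intervals $Q\subset\Z$, with the transformed operators and averages over $\xi$. Let $P_Q$ be the coordinate projection. First,
\begin{equation}\label{jensen}
\int\log\det(P_QK_t^*K_tP_Q)\ge|Q|\,L(t).
\end{equation}
To see this, sum Jensen's inequality $\log\langle v,(M+s)v\rangle\ge\langle v,\log(M+s)v\rangle$, with $M=K_t^*K_t$, over an eigenbasis of $P_QMP_Q$. Then average and let $s\downarrow0$. Second, for $s>0$,
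\begin{equation}\label{szego}
|Q|^{-1}\log\det(P_QK_t^*K_tP_Q+s)\longrightarrow\cT\big(\log(K_t^*K_t+s)\big)
\end{equation}
as $|Q|\to\infty$, uniformly in $\theta$ or $\xi$. For polynomials in place of the logarithm this follows from off-diagonal decay and unique ergodicity, and the general case follows by approximation. Bounded modifications of rank $o(|Q|)$ do not change the limit.

\begin{lemma}\label{quad}
We have $L(0)\ge0$, and $L(t)\le L(0)+C_0t^2$ for small $|t|$.
\end{lemma}

\begin{proof}
Let $Q$ be a square of side $\ell$. Let $E$ be the set of edges with an endpoint in a cell of $Q$, and let $K^E_t$ be the matrix (\ref{defK}) of this finite graph, with the complex weights $x^t_e$. It has $m\ell^2+O(\ell)$ rows, and they include all nonzero rows of $K_tP_Q$. By the Cauchy--Binet formula, $\det(P_QK_t^*K_tP_Q)$ is a sum of $e^{O(\ell\log\ell)}$ squared moduli of minors of $K_t^E$. Each minor omits $n=O(\ell)$ rows and $n$ columns.

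Such a minor of an antisymmetric matrix $A$ has modulus at most
\begin{equation}\label{minor}
2^n\max_R|\Pf A_{R^c}|^2,
\end{equation}
where $A_{R^c}$ omits the rows and columns in $R$. Indeed, the minor is the Grassmann integral of $e^{\bar\zeta A\zeta}$ times $2n$ of the variables. Substitute $\zeta=(\eta+i\eta')/\sqrt2$ and $\bar\zeta=(\eta-i\eta')/\sqrt2$. The exponent becomes $\frac12\eta A\eta+\frac12\eta'A\eta'$. The $2n$ factors give $4^n$ monomials with coefficients of modulus $2^{-n}$. Each integrates to zero or, up to sign, to a product of two such Pfaffians.

Now expand $\Pf(K_t^E)_{R^c}$ according to the set $E\setminus P$ of edges for which $h$ is paired with $\bar h$. The remaining indices are paired at their origins. The matrix $(\sgn(j-i))$ of even order has Pfaffian $1$. Hence
\[
|\Pf(K_t^E)_{R^c}|\le|x^t(E)|^{-1}\sum_{\partial P=S}|x^t(P)|
\le|x^t(E)|^{-1}\sum_{\partial P=\emptyset}|x^t(P)| .
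\]
Here $\partial P$ is the set of vertices of odd degree in $P$, and $S$ is determined by $R$. The second inequality holds because $|x_e^t|<1$, so that the ratio of the two sums is a spin correlation.

Since $\log x_e$ is real for real phases, $|x_e^t|=x_ee^{O(t^2)}$. By Theorem \ref{KW}, the right-hand side above is at most $e^{Ct^2\ell^2}|\Pf K_0^E|$. Therefore, for every $s>0$,
\[
\det(P_QK_t^*K_tP_Q)\le e^{C_0t^2\ell^2+O(\ell\log\ell)}\det\big((K_0^E)^*K_0^E+s\big).
\]
Take logarithms, apply (\ref{jensen}) and (\ref{szego}), and let $s\downarrow0$. This gives the upper bound. Finally, $|\Pf K_0^E|=Z/x(E)\ge1$, so (\ref{szego}) also gives $L(0)\ge0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{peaks}]
{\bf Step 1: Estimate for the determinant.}
Let $Q=\{-n,\dots,n\}$, $V_t=\widehat K_t(\xi)P_Q$ and $B_Q=V_0^*V_0$. The function $|Q|^{-1}\log\det B_Q$ of $\xi$ has mean at least $L(0)$, by (\ref{jensen}). It is at most $L(0)+o(1)$ uniformly, by (\ref{szego}). Hence it converges to $L(0)$ in measure.

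\medskip
{\bf Step 2: Estimate for the Green function.}
The matrix $V_{-t}^*V_t$ has entries $e^{-t(k-j)}(B_Q)_{kj}$. So its determinant is $\det B_Q$, and the $(0,k)$ block of its inverse is $e^{tk}B_Q^{-1}(0,k)$. With $M=m|Q|$, each of its cofactors is bounded by
\[
\|{\wedge}^{M-1}V_{-t}\|\,\|{\wedge}^{M-1}V_t\|
\le s^{-1}\det(V_{-t}^*V_{-t}+s)^{1/2}\det(V_t^*V_t+s)^{1/2}.
\]
Given a small $t>0$, use Lemma \ref{quad} to choose $s$ with
\[
\cT\big(\log(K_{\pm t}^*K_{\pm t}+s)\big)\le L(0)+(C_0+1)t^2 .
\]
Apply Cramer's rule with both $t$ and $-t$, together with (\ref{szego}) and Step 1. Outside a set of $\xi$ whose measure tends to zero as $n\to\infty$, we get
\begin{equation}\label{green}
|B_Q^{-1}(0,k)|\le e^{C_1t^2n-t|k|},\qquad k\in Q,
\end{equation}
where $C_1$ does not depend on $t$. Fix a small $t$ with $t<\rho_0/2$ and $C_1t<1/4$, and put $\rho=t/2$.

\medskip
{\bf Step 3: Counting the peaks.}
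Call $\xi$ good if $B_Q$ is invertible and
\[
\Gamma(\xi):=\sum_{k\in Q,\ j\notin Q}|B_Q^{-1}(0,k)|\,|B_{kj}|\,e^{\rho|j|}<1 .
\]
This condition is open in $(\xi,\alpha,\beta)$. By (\ref{green}), $\Gamma\le Ce^{-tn/4}$ outside the exceptional set. So we can fix $n$ and a finite union $\mathcal G$ of closed squares of good points with $|\mathcal G|>1-\delta/4$.

Suppose that $u$ is bounded and $\widehat K(\xi)u=0$. Then $Bu=0$, so for good $\xi$ we have
\[
|u_0|\le\Gamma(\xi)\sup_je^{-\rho|j|}|u_j| ,
\]
and $0$ is not a $\rho$-peak. After a shift of indices, $k$ is not a $\rho$-peak of a solution of $\widehat K(0)u=0$ whenever $k\alpha$ is good.

By unique ergodicity there is $N_1$ such that every orbit segment of $\xi\mapsto\xi+\alpha$ with $N_1$ points has at most $\delta N_1/3$ points outside $\mathcal G$. Since $\mathcal G$ is compact, the same bound holds, for nearby parameters, for the number of points that are not good. The integers in $I$ are covered by at most $3|I|/N_1$ such segments.
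\end{proof}

\section{Estimates for critical periodic models}

We first rewrite $K\psi=0$ as the usual propagation equation; compare \cite{CCK,Che}. Let $h_1,\dots,h_n$ be the oriented edges leaving a vertex, ordered by argument. Put
\[
X_-(h_j)=\sum_{l\ge j}\psi(h_l)-\sum_{l<j}\psi(h_l),\qquad X_+(h_j)=X_-(h_j)-2\psi(h_j).
\]
Then $X_+(h_j)=X_-(h_{j+1})$ and $X_+(h_n)=-X_-(h_1)$. We regard $X_-(h)$ and $X_+(h)$ as values at the corners to the right and to the left of $h$ at $o(h)$, and we call $X$ a \emph{spinor}. The correspondence $\psi\leftrightarrow X$ is bijective, and we identify the two. If $h$ is the orientation of $e$ with $\arg h<\pi$, then
\begin{equation}\label{eq}
\begin{aligned}
2KX(h)&=X_-(h)+X_+(h)-x_e^{-1}\big(X_-(\bar h)-X_+(\bar h)\big),\\
2KX(\bar h)&=X_-(\bar h)+X_+(\bar h)+x_e^{-1}\big(X_-(h)-X_+(h)\big).
\end{aligned}
\end{equation}
Let $\vartheta_e=2\arctan x_e$. Both expressions vanish exactly when the list
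\begin{equation}\label{list}
X_-(h),\quad X_+(h),\quad X_-(\bar h),\quad X_+(\bar h),\quad -X_-(h)
\end{equation}
consists of the values of some sinusoid $\lambda\cos\varphi+\mu\sin\varphi$ at
\[
\varphi=-\tfrac{\vartheta_e}2,\quad\tfrac{\vartheta_e}2,\quad\tfrac{\pi-\vartheta_e}2,\quad\tfrac{\pi+\vartheta_e}2,\quad\pi-\tfrac{\vartheta_e}2 .
\]

We call the four consecutive pairs in (\ref{list}) the \emph{sides} of $e$. Their \emph{gaps} in $\varphi$ are alternately $\vartheta_e$ and $\frac\pi2-\vartheta_e$. A spinor has two values on a side $s$, defined up to a common sign, and $|X|_s$ denotes their Euclidean norm. The sides form one cycle for each edge, one counterclockwise cycle around each vertex, and one counterclockwise cycle around each face. Every side lies on one edge cycle and on one vertex or face cycle.

A spinor changes sign when it is continued around any of these cycles. For edges and vertices this is part of the definition. For faces, take $x\equiv1$ on a torus quotient of $G$. The equations (\ref{eq}) then say that $X$ is constant along each face cycle. They have no nonzero solution, by Theorem \ref{KW}, since $Z_0=Z/4$. So the sign must change around each face.

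Let $X_1,X_2$ be real solutions, with coefficients $\lambda_j,\mu_j$ at $e$. Put
\[
r_e=\lambda_1\mu_2-\lambda_2\mu_1,\qquad \cX=X_1+iX_2 .
\]
If $\cX^-,\cX^+$ are the values on a side of $e$, then
\begin{equation}\label{wr}
\operatorname{Im}\big(\overline{\cX^-}\cX^+\big)=r_e\sin(\text{gap}),\qquad
\psi_1(h)\psi_2(\bar h)-\psi_1(\bar h)\psi_2(h)=r_e\sin^2\tfrac{\vartheta_e}2 .
\end{equation}

For solutions $X,Y$ on $G$, define $H_{X,Y}$ on $\Lambda$ by
\[
H_{X,Y}(v)-H_{X,Y}(f)=X(c)Y(c),
\]
where $c$ is the corner between the vertex $v$ and the face $f$. This is consistent because opposite corners in (\ref{list}) are $\pi/2$ apart. Following \cite{Che}, the \emph{s-embedding} and the \emph{origami map} of $\cX$ are $\cS=H_{\cX,\cX}$ and $\cQ=H_{\cX,\overline\cX}$. The embedding is \emph{proper} if its quadrilaterals are nondegenerate and do not overlap.

Adding the signed areas of the two triangles at the endpoints of $e$, we find that the quadrilateral of $e$ has signed area
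\[
\tfrac12\big(\lambda_1^2+\lambda_2^2+\mu_1^2+\mu_2^2\big)\,r_e\sin2\vartheta_e .
\]
This is at least $r_e^2\sin2\vartheta_e$ if $r_e>0$. Suppose that all $r_e$ are positive and that $H_{X_i,X_j}(u)=\nu_{ij}\cdot u+O(1)$ for some slopes $\nu_{ij}\in\R^2$. Summing the areas over large squares and using Stokes' formula, we obtain
\begin{equation}\label{area}
2\det(\nu_{11}-\nu_{22},\,\nu_{12})\ge c\,\inf_er_e^2 .
\end{equation}

We now introduce the periodic models. Let $q$ run through the large integers such that $\|q\alpha\|<\|k\alpha\|$ for $0<k<q$. Let $p\in\Z^2$ be nearest to $q\alpha$, and put $\alpha_q=p/q$. Then $\alpha_q\to\alpha$, and
\begin{equation}\label{dcq}
\|k\alpha_q\|\ge\|k\alpha\|-\tfrac12\|q\alpha\|\ge\tfrac\gamma2|k|^{-\tau},\qquad0<|k|\le q/2 .
\end{equation}
In particular, $z\mapsto z\cdot p$ maps $\Z^2$ onto $\Z/q\Z$. Let $G_q$ be the quotient of $G$ by the kernel of this map, with the couplings given by $\theta=0$ and the frequency $\alpha_q$. The shortest nonzero vector of the kernel tends to infinity with $q$. A function on $G_q$ has the expansion
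\[
\psi(z)=\sum_{k\in\Z/q\Z}u_k\,\ee(k\,z\cdot\alpha_q),\qquad\|\psi\|^2:=\sum_k|u_k|^2 .
\]
Its \emph{spectrum} is the support of $u$. If $K\psi=0$, the $q$-periodic extension of $u$ solves $\widehat K(0)u=0$ with frequency $\alpha_q$.

The critical point of a periodic model and the associated embedding are known \cite{Li,CDC,KLRR,Che}. We need them together with a bound that does not depend on the period.

\begin{lemma}\label{ring}
There is $\beta_q\in[c,C]$ at which the kernel $\cK$ of $K$ on $G_q$ has dimension two. For a suitably ordered real basis, all $r_e$ are positive, and $r_e\le Cr_{e'}$ whenever $e$ and $e'$ share a vertex.
\end{lemma}

\begin{proof}
Let $\phi$ be the FK measure on $G_q$. Its edge weights are $2x_e/(1-x_e)$. A uniformly chosen even subgraph of a $\phi$-random configuration $\omega$ has law $x(P)/Z$ \cite{GJ}. Let $\operatorname{rk}\omega\in\{0,1,2\}$ be the dimension of the space of homology classes modulo $2$ carried by $\omega$. The function $F=1-2^{1-\operatorname{rk}\omega}$ is increasing, and Theorem \ref{KW} gives
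\begin{equation}\label{pfF}
x(E)\Pf K=\pm Z\,\phi[F].
\end{equation}
As $\beta$ goes from $0$ to $\infty$, $\phi[F]$ goes from $-1$ to $1/2$. Let $\beta_q$ be a zero.

If all $x_e$ are small, $K$ is invertible because the entries $1/x_e$ dominate. At $x\equiv1$ the system (\ref{eq}) splits into invertible systems, one for each face. So $K$ is also invertible if all $x_e$ are near $1$. Both thresholds are independent of $q$, and therefore $\beta_q\in[c,C]$.

We claim that for two edges $e,e'$ of a common face,
\begin{equation}\label{cov}
0\le\Cov_\phi(F,\omega_e)\le C\,\Cov_\phi(F,\omega_{e'}).
\end{equation}
Let $g$ be the conditional expectation of $F$ given the edges of that face. It is increasing, and it has the same covariances as $F$ with $\omega_e$ and $\omega_{e'}$. Thus $0\le\Cov_\phi(F,\omega_e)\le\osc g$. Now condition on all edges outside the boundary of the face. By the FKG inequality, the conditional covariances of $g$ and $\omega_{e'}$ are nonnegative, and their mean is at most $\Cov_\phi(g,\omega_{e'})$. With probability at least $c$, all the outside edges that touch the face are closed. The conditional law is then the FK measure of a cycle. It has the form $(1-\kappa)\pi_0+\kappa\delta_{\mathbf1}$, where $\pi_0$ is a product measure and $\mathbf 1$ is the fully open configuration. Both $\kappa$ and the parameters of $\pi_0$ lie in $[c,1-c]$. Under this law the covariance is at least
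\[
\kappa(1-\kappa)\big(g(\mathbf1)-\pi_0[g]\big)\big(1-\pi_0[\omega_{e'}]\big)\ge c\,\osc g .
\]
This proves (\ref{cov}). Since $F$ is not constant, some edge has positive covariance with $F$, and hence all edges do.

Differentiating (\ref{pfF}) at $\beta_q$, we get
\[
\frac{\partial\Pf K}{\partial x_e}=\pm\frac{Z}{x(E)}\,\frac{\Cov_\phi(F,\omega_e)}{x_e(1-x_e)}\ne0,
\]
with the same sign for all $e$. So the antisymmetric matrix $\Pi$ of Pfaffian cofactors of $K$ is nonzero, and $\dim\cK=2$. Since $K\Pi=0$, this matrix is a multiple of $\psi_1\wedge\psi_2$, where $\psi_1,\psi_2$ is a real basis of $\cK$. Also $\partial\Pf K/\partial x_e=x_e^{-2}\Pi(h,\bar h)$ when $\arg h<\pi$. By (\ref{wr}), $r_e$ equals $\Cov_\phi(F,\omega_e)$ times a factor in $[c,C]$ and a nonzero factor independent of $e$. Two edges at a vertex are linked through boundedly many faces, so (\ref{cov}) completes the proof.
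\end{proof}

From now on $\beta=\beta_q$ on $G_q$. Fix exponents $\tau<a<b<1$. The main estimate of this section is the following.

\begin{theorem}\label{dim}
There is $N_0$, independent of $q$, such that the following holds for $N\ge N_0$. Let $\mathcal Y$ be a complex vector space of spinors on $G_q$ whose spectra lie in one arc of length at most $N$. If
\[
\|KY\|_\infty\le e^{-N^b}\|Y\|\qquad\text{for all }Y\in\mathcal Y,
\]
then $\dim\mathcal Y\le2$.
\end{theorem}

The proof uses two lemmas. The first is a weak inequality of Ingham type.

\begin{lemma}\label{sample}
If $N$ is large and the spectrum of $\psi$ lies in an arc of length at most $N$, then
\[
\max_{|z-z_0|\le N^a}|\psi(z)|\ge cN^{-1/2}\|\psi\|\qquad\text{for every }z_0\in\Z^2 .
\]
\end{lemma}

\begin{proof}
We may take $z_0=0$. By (\ref{dcq}), the frequencies $k\alpha_q$ are separated by $\eta=\frac\gamma2N^{-\tau}$. Choose $\chi\in C_c^\infty((-1,1)^2)$ with $\chi(0)=1$, and let $w(z)=\eta^2\check\chi(\eta z)$. Poisson summation gives
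\[
u_k=\sum_zw(z)\,\psi(z)\,\ee(-k\,z\cdot\alpha_q)
\]
for $k$ in the arc. We have $\sum|w|\le C$. Since $a>\tau$, we also have $\sum_{|z|>N^a}|w|\le N^{-2}$ for large $N$. It remains to use $\|\psi\|_\infty\le(N+1)^{1/2}\|\psi\|$ and $\max|u_k|\ge(N+1)^{-1/2}\|\psi\|$.
\end{proof}

Take the basis of Lemma \ref{ring}. By (\ref{wr}), the argument of $\cX$ increases along each side $s$ by an angle $a_s\in(0,\pi)$. On an edge cycle these angles add up to $\pi$, because the sinusoid traces half an ellipse. On any other cycle they add up to an odd multiple of $\pi$. On a torus the number of edges equals the number of vertices plus the number of faces. Hence
\begin{equation}\label{angles}
\sum_sa_s=\pi\qquad\text{on every edge, vertex and face cycle.}
\end{equation}
For each vertex $v$, put $r_v=r_e$ for some edge $e$ at $v$. Let $B_n(v)$ be the ball of radius $n\ge1$ in the graph metric.

\begin{lemma}\label{energy}
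There are nonnegative Hermitian forms $D_v$, vanishing on $\cK$, such that every complex spinor $Y$ on $G_q$ satisfies
\begin{equation}\label{en1}
\sum_vr_v^{-1}D_v(Y)\le C\,\|KY\|_\infty^2\sum_vr_v^{-1}.
\end{equation}
Moreover, for every side $s$ on the cycle of a vertex $v$,
\begin{equation}\label{en2}
\max_{B_n(v)}|Y|\le C^n\Big(|Y|_s+\|KY\|_\infty+\max_{w\in B_n(v)}D_w(Y)^{1/2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For a side $s$, let $y$ solve $y''+y=0$ on $[0,a_s]$ with end values $y^\pm=Y^\pm/|\cX^\pm|$. Set
\[
W_s(Y)=\int_0^{a_s}\big(|y'|^2-|y|^2\big)
=\frac{(|y^-|^2+|y^+|^2)\cos a_s-2\operatorname{Re}\big(\overline{y^-}y^+\big)}{\sin a_s}.
\]
Let $W_e,W_v,W_f$ be the sums of $W_s$ over the cycles of an edge, a vertex and a face. By (\ref{angles}), the functions $y$ along one cycle join to a continuous function of $\varphi=\arg\cX$ with $y(\varphi+\pi)=-y(\varphi)$. By Wirtinger's inequality, each of these sums is nonnegative. It vanishes when $y$ is a single sinusoid, and hence on $\cK$. Grouping the sides in two ways gives
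\begin{equation}\label{id}
\sum_vW_v+\sum_fW_f=\sum_eW_e .
\end{equation}

Each of these forms has a cyclic tridiagonal matrix. By (\ref{wr}), the off-diagonal entry belonging to a side of $e$ is $-1/(r_e\sin(\text{gap}))$. The diagonal of $W_e$ is determined by the fact that its matrix annihilates the sinusoids. So $r_eW_e$ depends only on $\vartheta_e$ and vanishes on the solutions of (\ref{eq}) at $e$. It follows that
\[
r_eW_e(Y)\le C\big(|KY(h)|^2+|KY(\bar h)|^2\big).
\]
Together with (\ref{id}), this proves (\ref{en1}) for $D_v=r_vW_v$.

By Lemma \ref{ring}, the off-diagonal entries of $D_v$ along its cycle have moduli in $[c,C]$. Applying (\ref{id}) to a spinor supported at one corner shows that its diagonal entries are at most $C$. Since the matrix is nonnegative and bounded, its product with $Y$ has norm at most $CD_v(Y)^{1/2}$. This is a three-term recursion around $v$, with bounded coefficients and an error term. It bounds all values of $Y$ at $v$ by $C(|Y|_s+D_v(Y)^{1/2})$. In turn, (\ref{eq}) bounds the two values at one end of an edge by those at the other end and $\|KY\|_\infty$. Alternating these two bounds along a path gives (\ref{en2}).
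\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{dim}]
Suppose that $Y_1,Y_2,Y_3\in\mathcal Y$ are orthonormal, and put $\Delta_w=\sum_iD_w(Y_i)$. Take $n=\lceil CN^a\rceil$, so that $B_n(v)$ contains all cells within distance $N^a$ of the cell of $v$. By Lemma \ref{ring} and (\ref{en1}),
\[
\sum_vr_v^{-1}\sum_{w\in B_n(v)}\Delta_w\le C^n\sum_wr_w^{-1}\Delta_w\le C^ne^{-2N^b}\sum_vr_v^{-1}.
\]
So there is a vertex $v$ such that $\Delta_w\le C^ne^{-2N^b}$ throughout $B_n(v)$.

Some unit vector $Y$ in the span of the $Y_i$ vanishes on a side at $v$, since this imposes only two conditions. We have $D_w(Y)\le\Delta_w$. Lemma \ref{sample} and (\ref{en2}) now give
\[
cN^{-1/2}\le e^{CN^a-N^b},
\]
which is false for large $N$.
\end{proof}

\section{Regularity of zero modes}

Pass to a subsequence along which $\beta_q\to\beta_*\in(0,\infty)$. Choose a real orthonormal basis of $\cK$ with $r_e>0$. Let $u_k$ be the $m\times2$ matrix of its Fourier coefficients, extended periodically to $k\in\Z$. Let $k_0$ maximize $|u_k|$, and write $d(k)=\dist(k-k_0,q\Z)$.

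\begin{theorem}\label{decay}
For all large $q$ in the subsequence, $|u_k|\le Ce^{-c\,d(k)}$ for every $k$, and $r_e\ge c$ for every $e$.
\end{theorem}

\begin{proof}
{\bf Step 1: Set-up.}
Take $\rho$ from Theorem \ref{peaks} at $(\alpha,\beta_*)$, and define
\[
U(t)=\max_{j\in\Z}\big(\log|u_j|-\rho|t-j|\big),\qquad t\in\R .
\]
This function is piecewise linear with slopes $\pm\rho$, and its maximum is $U(k_0)\le\log\sqrt2$. Each local maximum is attained at a $\rho$-peak $k$, where $U(k)=\log|u_k|$.

A \emph{bump of height $s>0$} is an open interval $(t_1,t_2)$ of length at most $q$ such that
\[
U(t_1)=U(t_2)=\max_{(t_1,t_2)}U-s .
\]
Let $\widetilde u$ be the restriction of $u$ to a bump. Since $\widehat K(0)u=0$, the sequence $\widehat K(0)\widetilde u$ involves only pairs of indices separated by $t_1$ or $t_2$. Moreover $|u_j|\le e^{U(t_i)+\rho|j-t_i|}$. Hence $\|\widehat K(0)\widetilde u\|_{\ell^1}\le Ce^{U(t_1)}$. Normalizing the larger column of $\widetilde u$, we obtain a spinor $Y$ with spectrum in the bump and
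\begin{equation}\label{bump}
\|Y\|=1,\qquad\|KY\|_\infty\le Ce^{-s}.
\end{equation}
By Theorem \ref{dim}, if $s$ is large, an interval of length at most $\min\{q,(s/2)^{1/b}\}$ contains at most two disjoint bumps of height $s$.

\medskip
{\bf Step 2: Estimate for the oscillation.}
We claim that there is $N_1$ such that, for large $q$,
\begin{equation}\label{osc}
\osc_IU\ge\frac\rho{16}\,|I|\qquad\text{whenever }N_1\le|I|\le q .
\end{equation}
For each level $y$, consider the components of $\{U>y\}$ that are contained in the interior of $I$. Assign each component to its leftmost highest point. For a peak $k$, let $s_k$ be the supremum of $U(k)-y$ over the levels at which a component is assigned to $k$, with $s_k=0$ if there is none. The total variation of $U$ on $I$ is the integral over $y$ of the number of solutions of $U=y$. Therefore
\[
\rho|I|\le2\osc_IU+2\sum_ks_k=2\osc_IU+2\int_0^{\osc_IU}n(s)\,ds,
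\]
where $n(s)$ is the number of peaks with $s_k>s$.

If $s_k>s$, the component of $\{U>U(k)-s\}$ that contains $k$ is a bump of height $s$, and $k$ is its leftmost highest point. These bumps are disjoint. Indeed, if two of them meet, the one at the lower level contains the other. Their peaks then have equal heights, and so coincide. Cutting $I$ into pieces of length at most $(s/2)^{1/b}$, we get from Step 1 that
\[
n(s)\le3|I|(s/2)^{-1/b}+3\qquad\text{for }s\ge s_0 .
\]
Since $b<1$, we may fix $s_0$ so large that $3\int_{s_0}^\infty(s/2)^{-1/b}ds\le\rho/8$. Now apply Theorem \ref{peaks} with $\delta=\rho/(8s_0)$. It gives $n(s)\le\delta|I|$ for all $s$, provided that $|I|\ge N_1$ and $q$ is large. Altogether,
\[
\rho|I|\le8\osc_IU+\rho|I|/2,
\]
which is (\ref{osc}).

\medskip
{\bf Step 3: Splitting of the kernel.}
Put $c_1=\rho/320$. Among the integers with $U(k)\ge U(k_0)-c_1d(k)$, let $k_1$ have the largest value $d=d(k_1)$. The decay estimate will follow once we show $d\le C$. Suppose that $d$ is large, and write $\approx$ for equality up to $Ce^{-cd}$.

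Let $P$ be the projection onto the frequencies with $d(k)\le2d$. By the choice of $d$, every unit $X\in\cK$ satisfies $PX\approx X$ uniformly. Apply Lemma \ref{sample} to $PX$ and then (\ref{en2}) to $X$. We get $|X|_s\ge e^{-Cd^a}$ on every side $s$ at a vertex. This bounds from below both singular values of the $2\times2$ matrix of values of our basis on $s$. By (\ref{wr}),
\begin{equation}\label{low}
r_e\ge e^{-Cd^a}\qquad\text{for all }e .
\end{equation}

By (\ref{osc}), $U$ falls to $U(k_0)-2c_1d$ within distance $d/10$ on each side of $k_0$, and likewise of $k_1$. So both points lie in bumps of height at least $c_1d$. Let $Y_0,Y_1$ be the corresponding spinors (\ref{bump}). Their spectra lie in arcs $I_0,I_1$ of length at most $d/5$, which are at distance at least $4d/5$ in $\Z/q\Z$.

If $Y_i$ is at distance $\eta>0$ from $P\cK$, then $\|KY\|_\infty\le C\eta^{-1}e^{-cd}\|Y\|$ on the three-dimensional space $P\cK+\C Y_i$. Theorem \ref{dim}, with $N=4d$, forces $\eta\approx0$. Thus $Y_0,Y_1$ form an orthonormal basis of $\cK$ up to errors $Ce^{-cd}$.

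\medskip
{\bf Step 4: Estimate for the area.}
The space $\cK$ is invariant under complex conjugation. The spectrum of $\overline{Y_0}$ lies in $-I_0$, which misses $I_0$ or $I_1$. This leaves two cases, with $|\zeta|=1$ in each.

If $\overline{Y_0}\approx\zeta Y_0$, then by orthogonality $\overline{Y_1}$ is also close to a multiple of $Y_1$. After multiplication by unimodular constants, we have $Y_0\approx X_1$ and $Y_1\approx X_2$ with real $X_1,X_2\in\cK$. If $\overline{Y_0}\approx\zeta Y_1$, we write $\sqrt2\,Y_0\approx X_1+iX_2$ with real $X_1,X_2\in\cK$.

Because $I_0$ and $I_1$ are disjoint, the product of any component of $Y_0$ with any component of $\overline{Y_1}$ has mean zero over the cells. In the second case this says that the product of any two components of $Y_0$ has mean $\approx0$. In both cases, therefore, the Gram matrix of $X_1,X_2$ is $\approx I$, and the mean of $X_1X_2$ over the translates of any corner is $\approx0$.

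Each coordinate of the slope $\nu_{ij}$ is a fixed signed sum of such means of $X_iX_j$. Hence $\nu_{12}\approx0$ and $|\nu_{11}|+|\nu_{22}|\le C$. After exchanging $X_1$ and $X_2$ if necessary, (\ref{area}) gives $\inf_er_e\le Ce^{-cd}$. This contradicts (\ref{low}) for large $d$.

Thus $d\le C$, which proves the decay of $u$. The proof of (\ref{low}) now applies with a large fixed number in place of $d$, and it gives $r_e\ge c$.
\end{proof}

To pass from an embedding to the interfaces we use the following result.

\begin{theorem}\label{chelkak}
Suppose that $(G,x)$ has a proper s-embedding $\cS$ covering $\C$, with edge lengths in $[c,C]$, angles at least $c$, and bounded origami map. Then each large annulus $\{R\le|w-w_0|_\infty\le3R\}$ contains an open circuit around its hole with probability bounded below, under free boundary conditions. The same is true for the dual model. Moreover, statement (ii) of Theorem \ref{main1} holds with $\delta\cS$ in place of $\delta\Phi$.
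\end{theorem}

\begin{proof}
The hypotheses are the conditions \textsc{Unif}$(\delta)$ and \textsc{Flat}$(\delta)$ of \cite{Che} for $\delta\cS$. The circuit estimates are \cite[Corollary 1.4]{Che}. The convergence of interfaces is the consequence of \cite[Theorems 1.2 and 1.3]{Che} and \cite{KS,Kar} that is recorded after that corollary; see also \cite{Park}. In \cite{Che} the spins sit on the faces. That model is the Kramers--Wannier dual of ours and has the same FK interfaces.
\end{proof}

We first prove Theorem \ref{main2} at $\beta_*$. The equality $\beta_*=\beta_c$ is established afterwards, in the proof of Theorem \ref{main1}.

\begin{proof}[\bf Proof of Theorem \ref{main2}]
{\bf Step 1: Passage to the limit.}
Our basis is real, so $-k_0$ also maximizes $|u_k|$. By Theorem \ref{decay}, this maximum is at least $c$, and $2k_0=j+lq$ with integers $j,l$ and $|j|\le C$. The basis therefore has the form $\chi(z)g(z\cdot\alpha_q)$, where
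\[
\chi(z)=(-1)^{l\,z\cdot p},\qquad g(t)=\sum_{-q/2<k\le q/2}u_{k_0+k}\,\ee\big((k+j/2)t\big).
\]
Along a subsequence, $\chi$ and $j$ are constant and $g$ converges uniformly in a complex strip. The limit, again denoted by $g$, is analytic and satisfies $g(t+1)=\pm g(t)$.

For $\theta=0$, the columns $X_1,X_2$ of
\[
z\mapsto\chi(z)\,g(\theta+z\cdot\alpha)
\]
are real solutions at $(\alpha,\beta_*)$, with $r_e\ge c$ and (\ref{angles}). These properties extend to every $\theta$ by continuity, because $\Z^2\cdot\alpha$ is dense in $\T$. They also hold, with another constant, for every basis of the same orientation.

\medskip
{\bf Step 2: Choice of the basis.}
The increments of $H_{X_i,X_j}$ under the two unit translations are analytic $1$-periodic functions $F_1,F_2$ of $\theta+z\cdot\alpha$. They satisfy
\[
\widehat F_1(k)\big(\ee(k\alpha_2)-1\big)=\widehat F_2(k)\big(\ee(k\alpha_1)-1\big).
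\]
By (\ref{dc}), there is an analytic periodic function $f$ with $F_n=\widehat F_n(0)+f(\cdot+\alpha_n)-f$ for $n=1,2$. So $H_{X_i,X_j}(u)=\nu_{ij}\cdot u+O(1)$, with slopes independent of $\theta$.

The three vectors $\nu_{11},\nu_{12},\nu_{22}\in\R^2$ satisfy a nontrivial linear relation. Its coefficients form a symmetric $2\times2$ matrix. By Sylvester's law of inertia, a change of basis that preserves orientation brings the relation to one of the forms
\[
\nu_{12}=0,\qquad\nu_{11}=0,\qquad\nu_{11}+\nu_{22}=0 .
\]
The first contradicts (\ref{area}). For the second, apply (\ref{area}) to $(tX_1,X_2)$. The left-hand side is $O(t)$ and the right-hand side is at least $ct^2$, which is impossible for large $t$. Hence the third form holds, and $\cQ=H_{X_1,X_1}+H_{X_2,X_2}$ is bounded. Put
\[
\Phi(u)=(\nu_{11}-\nu_{22})\cdot u+2i\,\nu_{12}\cdot u .
\]
This map is invertible by (\ref{area}), and (\ref{flat}) holds.

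\medskip
{\bf Step 3: Properness.}
Since $|\cX|\le C$ and $r_e\ge c$, (\ref{wr}) gives $|\cX|\ge c$ and $\sin a_s\ge c$. The edge lengths of $\cS$ are $|\cX|^2$, and the angles of its quadrilaterals are $2a_s$. This proves the stated bounds.

By (\ref{angles}), the angles of each quadrilateral add up to $2\pi$, so it is simple and positively oriented. The angles around each point of $\Lambda$ also add up to $2\pi$. Thus $\cS$ extends to a local homeomorphism of the plane at bounded distance from $\Phi$. Such a map is a covering, and hence a homeomorphism.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Theorem \ref{chelkak} and (\ref{flat}) give (i) and (ii) at $\beta_*$, for every $\theta$. The dual circuits exclude an infinite cluster, so $\beta_*\le\beta_c$. The reverse inequality follows from a standard sharp-threshold argument, which we include.

Let $A$ be the event that a given $2n\times n$ rectangle has an open crossing in the long direction. Let $\phi_\beta$ be the free measure on the concentric square of side $100n$. The circuit estimate and the FKG inequality give $\phi_{\beta_*}(A)\ge c$.

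To determine $A$, choose uniformly one of $n$ equally spaced lines parallel to the long sides, and explore the dual-open clusters in the rectangle that meet it. For $\beta\ge\beta_*$, the open circuits show that an edge at distance $R$ from the line is examined with probability at most $CR^{-c}$. So every edge is examined with probability at most $Cn^{-c}$. By \cite[Theorem 1.1]{DRT}, under a monotonic measure the variance of an increasing event is at most the sum of its covariances with the edges, each weighted by the probability that the edge is examined. Consequently,
\[
\frac{d}{d\beta}\phi_\beta(A)\ge c\sum_e\Cov_{\phi_\beta}(\mathbf 1_A,\omega_e)\ge c\,n^c\,\phi_\beta(A)\big(1-\phi_\beta(A)\big).
\]
It follows that $1-\phi_\beta(A)\le Ce^{-c(\beta-\beta_*)n^c}$ for $\beta>\beta_*$. The infinite-volume measure dominates $\phi_\beta$. Take alternately horizontal and vertical rectangles with a common corner and $n=2,4,8,\dots$. By the Borel--Cantelli lemma, all but finitely many of them are crossed, and these crossings form an infinite cluster. Hence $\beta_c=\beta_*$.
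\end{proof}

\end{document}
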